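\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\cokJ}{\mathrm{cok}J}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Commuting rotations and diffeomorphisms of exotic spheres]{Commuting rotations, higher commutators, and diffeomorphism groups of exotic spheres}
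\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homotopy type of the classifying space of the diffeomorphism group distinguishes the standard sphere from every exotic sphere of dimension $d\ge7$, with the possible exception of the Kervaire spheres. For orientation-preserving diffeomorphisms, it distinguishes the standard sphere from every homotopy sphere that does not bound a parallelizable manifold, hence from every exotic sphere of even dimension. The proof extends the Milnor--Munkres--Novikov obstruction from a commuting pair of matrices to a maximal torus.
\end{abstract}

\section{Introduction}

\subsection{Twisting a homotopy sphere}
Let $\Theta_d$ be the group of homotopy $d$-spheres, and let $\bP_{d+1}\subset\Theta_d$ consist of those that bound parallelizable manifolds \cite{KM}. This subgroup is zero for even $d$, and it is generated by the Kervaire sphere for $d\equiv1\pmod4$. Throughout, $d\ge7$ and $\Sigma\in\Theta_d$.

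Our starting point is a mechanism of Bustamante--Tshishiku \cite{BT}. The matrices
\begin{equation}\label{eqn:pair}
D_1=\diag(-1,-1,1,1,\dots,1),\qquad D_2=\diag(-1,1,-1,1,\dots,1)
\end{equation}
commute and have rotation index $1$. Equivalently, the flat bundle they define over the $2$-torus has $w_2\neq0$. If each is deformed to the identity along a collar, then the commutator of the resulting diffeomorphisms is the twist by the generator of $\pi_1\SO(d)$. On $\Sigma$, this twist is the Milnor--Munkres--Novikov product $\eta\cdot\Sigma\in\Theta_{d+1}$. Thus $\eta\cdot\Sigma$ obstructs carrying the commuting pair over to $\Sigma$.

The obstruction often vanishes, for instance when $\Sigma$ has odd order. In this paper we replace the pair by a maximal torus of rotations. The resulting obstruction sees all of $\Theta_d/\bP_{d+1}$, and we apply it to the topology of diffeomorphism groups.

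\subsection{Diffeomorphism groups of exotic spheres}
The abstract group $\Diff(M)$ determines the smooth manifold $M$ \cite{Fil}. It is an old problem, going back at least to Dwyer--Szczarba \cite{DS}, to understand how much of the smooth structure is remembered by the homotopy type of $B\Diff(M)$, that is, by the theory of smooth $M$-bundles. The basic case is the following question: can $B\Diff(\Sigma)$ and $B\Diff(S^d)$ be homotopy equivalent when $\Sigma$ is exotic?

Earlier results point both ways. Dwyer--Szczarba showed that the rational homotopy type of $B\Diff_0(M)$ is insensitive to the smooth structure. Krannich \cite{Kr} showed, for simply connected $M$ of even dimension, that the characteristic classes of $M$-bundles and of $M\#\Sigma$-bundles agree in a range once the order of $\Sigma$ is inverted, and he gave examples where inverting it is necessary. By work of Levine and Kreck \cite{Lev,Kre} (see also \cite[\S1]{BKKT}),
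\begin{equation}\label{eqn:pi0}
\pi_0\Diff^+(\Sigma)\cong\Theta_{d+1}/\langle\eta\cdot\Sigma\rangle,
\end{equation}
so spheres with $\eta\cdot\Sigma\ne0$ are detected. We claim no novelty for agreement away from the order of $\Sigma$, or for disagreement in particular examples. The point of our results is that they need no information about the individual sphere.

\begin{theoremalpha}\label{thm:full}
If $B\Diff(\Sigma)$ is homotopy equivalent to $B\Diff(S^d)$, then $\Sigma$ is the standard sphere or the Kervaire sphere. In particular, for $d\not\equiv1\pmod4$ the two spaces are homotopy equivalent if and only if $\Sigma$ is diffeomorphic to $S^d$.
\end{theoremalpha}

For example, Theorem \ref{thm:full} applies to the element of order $2$ in $\Theta_7\cong\Z/28$, which has an orientation-reversing diffeomorphism and satisfies $\eta\cdot\Sigma=0$. For orientation-preserving diffeomorphisms we obtain a statement at each prime.

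\begin{theoremalpha}\label{thm:oriented}
Let $p$ be a prime dividing the order of $\Sigma$ in $\Theta_d/\bP_{d+1}$. Then no map
\[B\Diff^+(S^d)\to B\Diff^+(\Sigma)\]
induces an isomorphism on mod $p$ cohomology. In particular, for even $d$ the two spaces are homotopy equivalent if and only if $\Sigma$ is diffeomorphic to $S^d$.
\end{theoremalpha}

The maps in these theorems are arbitrary. They are not assumed to be compatible with the universal bundles.

\begin{rmk}
Two cases remain open. We do not decide whether an exotic Kervaire sphere is an exception in Theorem \ref{thm:full}, and Theorem \ref{thm:oriented} says nothing about spheres in $\bP_{d+1}$. The subgroup $\bP_{d+1}$ is also the dividing line for a different invariant, built from framed configuration spaces \cite{KKM}.
\end{rmk}

\subsection{Homotopy coherent rotations}
The standard sphere is the fiber of a bundle over $B\SO(d+1)$ with nonzero characteristic classes. We deduce Theorems \ref{thm:full} and \ref{thm:oriented} from the fact that most exotic spheres are not. For an oriented spherical fibration, write $q=1+q_1+q_2+\cdots$ for the total Stiefel--Whitney class if $p=2$, and for the total mod $p$ Wu class if $p$ is odd.

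\begin{theoremalpha}\label{thm:bundle}
Let $p$ be a prime, and let $\pi:E\to B\SO(d+1)$ be a smooth $\Sigma$-bundle with $q(\pi)\neq1$.
\begin{enumerate}
\item[(i)] The order of $\Sigma$ in $\Theta_d/\bP_{d+1}$ is prime to $p$.
\item[(ii)] If $p=2$, $d\equiv3\pmod4$, and $\pi$ extends to a smooth bundle over $B\OO(d+1)$, then $\Sigma$ has odd order in $\Theta_d$.
\end{enumerate}
\end{theoremalpha}

A bundle over $BG$ is a homotopy coherent $G$-action, so Theorem \ref{thm:bundle} is a coherent counterpart of the classical bounds on the symmetry of exotic spheres \cite{Hs,LY}. It does not follow from them, because coherent actions on homotopy spheres need not come from actions \cite{KRW}.

\subsection*{Proof techniques}
A $\Sigma$-bundle yields an extension of $[\Sigma]\in\pi_d(\Top/\OO)$ over a Thom space, and $\eta\cdot\Sigma$ is the first obstruction to such an extension. For actual group actions, related uses of Thom spaces and composition products are due to Bredon and Schultz \cite{Br,Sch}. In even dimensions we show that the extension is impossible, using the Segal conjecture for a maximal torus together with the pair \eqref{eqn:pair}. In odd dimensions we replace the $2$-torus of \cite{BT}, whose top cell is attached by a commutator, by a product of $2$-spheres, whose top cell is attached by a higher Whitehead product \cite{Po}. To handle arbitrary homotopy equivalences we restrict to elementary abelian subgroups, in the manner of \cite{DMW}, and play the rotations against the multiplication on $B\Diff_\partial(D^d)$.

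\subsection*{Section outline}
Section \ref{sec:class} constructs the obstruction, and Section \ref{sec:wu} studies $\Sigma$-bundles over $B\SO(d+1)$. Theorem \ref{thm:bundle} is proved in Sections \ref{sec:even} and \ref{sec:odd}. Section \ref{sec:groups} deduces Theorems \ref{thm:full} and \ref{thm:oriented}.

\section{The obstruction class}\label{sec:class}

Put $n=d+1$. We use the following standard facts \cite{BV,KS,MM}. There is a fibration of infinite loop spaces
\[B\OO\to B\Top\xrightarrow{\ \partial\ }B(\Top/\OO).\]
The space $\Top/\OO$ is simply connected with finite homotopy groups, and $\pi_d(\Top/\OO)\cong\Theta_d$. The subgroup $\bP_n$ is the kernel of $\pi_d(\Top/\OO)\to\pi_d(\G/\OO)$. It is also the image of
\begin{equation}\label{eqn:bP}
\pi_n(\G/\Top)\to\pi_n(B\Top)\xrightarrow{\ \partial\ }\pi_n\big(B(\Top/\OO)\big)\cong\Theta_d.
\end{equation}

Let $\pi:E\to B$ be an oriented smooth $\Sigma$-bundle over a connected CW complex, with vertical tangent bundle $\tau$. Since $\Sigma$ is homeomorphic to $S^d$, the fiberwise open cone on $E$ is a topological $\R^n$-bundle $\xi$ over $B$. The mapping cone $\Th(\pi)$ of $\pi$ is the Thom space of $\xi$, and a single fiber gives its bottom cell $S^n$.

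\begin{lem}\label{lem:class}
There is a map $o:\Th(\pi)\to B(\Top/\OO)$ that restricts to $\partial\xi$ on $B$ and to $\pm[\Sigma]$ on the bottom cell.
\end{lem}

\begin{proof}
The total space of $\xi$ retracts to $B$, and its vertical tangent microbundle is the pullback of $\xi$. The complement of the zero section is the smooth bundle $E\times\R\to B$, so there the microbundle is reduced to the vector bundle $\tau\oplus\R$. This reduction is a null-homotopy of $\partial\xi\circ\pi$, and it defines $o$. On one fiber, $o$ is the obstruction to extending the smooth structure of $\Sigma\times\R$ over the cone point. Up to sign, this is $[\Sigma]$.
\end{proof}

\begin{lem}\label{lem:tangent}
The pullback of $\pi$ to $E$ is fiber homotopy equivalent to the sphere bundle of $\tau\oplus\R$. The map $[\Sigma]:S^d\to\Top/\OO$ extends over the Thom space $\Th(\tau)$.
\end{lem}

\begin{proof}
The bundle $E\times_BE\to E$ has the diagonal as a section, with fiberwise normal bundle $\tau$. Collapsing the complement of a tubular neighborhood gives a map to the fiberwise one-point compactification of $\tau$. It has degree one on fibers, which proves the first claim. So the Thom space of $E\times_BE\to E$ is the suspension of $\Th(\tau)$. Apply Lemma \ref{lem:class} to this bundle and take the adjoint.
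\end{proof}

\begin{rmk}\label{rmk:MMN}
Suppose that $\tau$ pulls back, along some map from the $2$-torus, to the flat bundle of the pair \eqref{eqn:pair}. As $w_2\ne0$, the top cell of the Thom space of that bundle is attached to the bottom cell by $\eta$. Lemma \ref{lem:tangent} then forces $\eta\cdot\Sigma=0$. This is the commutator obstruction of \cite{BT}.
\end{rmk}

Next suppose that $n=2m$, and let $M=(S^2)^m$. Let $c:M\to S^n$ collapse the complement of the top cell. Smashing $m$ copies of the stable inclusion $S^2\to S^2\vee S^0\simeq S^2_+$ gives a stable map $y:S^n\to M_+$ with $cy=1$. If $\sigma:M\to M$ is a basepoint-preserving reflection of one factor, then $\sigma y=-y$. For every connected infinite loop space $Z$ we get a homomorphism $y^*:[M,Z]\to\pi_n(Z)$, natural for infinite loop maps.

\begin{lem}\label{lem:product}
For an oriented smooth $\Sigma$-bundle over $M$ with Euler number $\lambda$,
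\[\partial(y^*\xi)=\pm\lambda[\Sigma].\]
\end{lem}

\begin{proof}
The space $\Th(\pi)$ is $(n-1)$-connected, $M$ has dimension $n$, and the Thom class restricts to the Euler class on $M$. So the inclusion $M\to\Th(\pi)$ is homotopic to $c$ followed by $\lambda$ times the bottom cell. Lemma \ref{lem:class} gives $\partial\xi=c^*(\pm\lambda[\Sigma])$. Now apply $y^*$.
\end{proof}

\section{Bundles over $B\SO(n)$}\label{sec:wu}

Fix a prime $p$. The groups $\Theta_7/\bP_8$ and $\Theta_8$ have no odd torsion, so for the rest of the paper we may and do assume that $p=2$ or $d\ge9$. Cohomology has coefficients in $\F_p$ unless others are shown. Write $P=\sum P^a$ for the total reduced power, with $P^a=\mathrm{Sq}^a$ if $p=2$. Put
\[N=n\ \text{ if $p=2$},\qquad N=\lfloor n/2\rfloor\ \text{ if $p$ is odd}.\]

\subsection{Wu systems}
Take $N$ variables $z_i$, of degree $1$ if $p=2$ and of degree $2$ otherwise, with $P(z_i)=z_i+z_i^p$. Let $\mathcal Q=\F_p[q_1,\dots,q_N]$ be the ring of symmetric polynomials in the $z_i^{p-1}$, where $q_j$ is the $j$th elementary symmetric function. A \emph{Wu system} on a space $X$ is a graded ring homomorphism $\mathcal Q\to H^*(X)$ that commutes with $P$. We denote it by the image $q$ of $1+q_1+\dots+q_N$.

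\begin{lem}\label{lem:wu}
Let $U$ be the Thom class of a fibration with fiber $S^d$, oriented if $p$ is odd. The class $q$ defined by $P(U)=qU$ is a Wu system.
\end{lem}

\begin{proof}
This is Wu's formula, and we recall the argument. By instability, $q_b=0$ for $b>N$, and $P^aq_b=0$ for $a>(p-1)b$. For $0<a\le(p-1)b$, the Adem relation expresses $P^aP^bU$ through terms $P^{a+b-c}P^cU$ with $c<b$. By the Cartan formula and induction on $b$ and then $a$, the class $P^aq_b$ is a universal polynomial in the $q_i$. The same polynomial applies to a sum of $N$ universal line bundles, whose classes $q_i$ generate $\mathcal Q$.
\end{proof}

For an elementary abelian $p$-group $A$, let $R(A)$ be the quotient of $H^*(BA)$ by its nilradical. This is a polynomial ring on the dual of $A$, and $P$ acts on it.

\begin{lem}\label{lem:split}
The image in $R(A)$ of a Wu system on $BA$ has the form
\[q=\prod_{i=1}^j\big(1+\ell_i^{\,p-1}\big)\]
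with $j\le N$ and nonzero linear forms $\ell_i$. The lines $\langle\ell_i\rangle$, with their multiplicities, are determined by $q$.
\end{lem}

\begin{proof}
Let $j$ be maximal with $q_j\ne0$ in $R(A)$. In $\mathcal Q$ we have $P(q_j)\equiv q_j\,q^{p-1}$ modulo $q_{j+1},\dots,q_N$, as one sees by setting $z_{j+1}=\dots=z_N=0$. So the ideal $(q_j)\subset R(A)$ is stable under $P$. By a theorem of Serre \cite{Se}, the minimal primes over a homogeneous $P$-stable ideal are generated by linear forms. Hence $q_j$ is a scalar multiple of a product $\prod\ell^{\,m_\ell}$ of pairwise non-proportional linear forms, and
\[q^{p-1}=P(q_j)/q_j=\prod\big(1+\ell^{\,p-1}\big)^{m_\ell}.\]
The polynomials $1+\ell^{\,p-1}$ are squarefree and pairwise coprime. Therefore $p-1$ divides each $m_\ell$, and both claims follow.
\end{proof}

\subsection{The total space}
From now on, $A\subset\SO(n)$ is the group of diagonal matrices if $p=2$, and the $p$-torsion subgroup of the standard maximal torus if $p$ is odd. Let $W$ be the group of automorphisms of $A$ induced by signed permutation matrices in $\SO(n)$. The map $H^*(B\SO(n))\to R(A)$ is injective, and its image is fixed by $W$. The universal bundle $\gamma$ has
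\[q(\gamma)=\prod_{i=1}^N\big(1+x_i^{\,p-1}\big)\in R(A),\]
where the $x_i$ are the coordinate characters.

The $N$ lines $\langle x_i\rangle$ form one $W$-orbit, and \emph{every other orbit of lines has more than $N$ elements}. Indeed, for $p=2$ a character is a subset of $\{1,\dots,n\}$ up to complement, and $n\ge8$. The other orbits have size $\binom nk$ with $2\le k<n/2$, or $\frac12\binom n{n/2}$. For odd $p$ we have $N\ge5$. A form involving exactly $k$ coordinates gives an orbit of at least $2^{k-1}\binom Nk$ lines if $2\le k<N$, and of at least $2^{N-2}$ lines if $k=N$.

\begin{prop}\label{prop:total}
Let $\pi:E\to B\SO(n)$ be a smooth $\Sigma$-bundle with $q(\pi)\ne1$. Then $q(\pi)=q(\gamma)$, and the classifying map $\tau:E\to B\SO(d)$ induces an isomorphism on mod $p$ cohomology.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:wu} and \ref{lem:split}, $q(\pi)$ determines a nonempty $W$-invariant collection of at most $N$ lines. It must consist of the $\langle x_i\rangle$, so $q(\pi)=q(\gamma)$. By Lemma \ref{lem:tangent},
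\begin{equation}\label{eqn:qtau}
q(\tau)=\pi^*q(\pi)=\pi^*q(\gamma).
\end{equation}

Suppose $p=2$. The mod $2$ Euler class of $\pi$ is $w_n$, so the Gysin sequence gives $H^*(E)=\F_2[w_2,\dots,w_d]$. Now \eqref{eqn:qtau} proves the claim.

Suppose $p$ is odd. If $n$ is odd, then $H^*(E)$ is free over $H^*(B\SO(n))$ on generators of degrees $0$ and $d$. If $n$ is even, then the Euler class $e$ of $\pi$ satisfies $e^{p-1}=q_N(\pi)\ne0$, and $H^*(E)=H^*(B\SO(n))/(e)$. In both cases $H^*(E)$ has the same Poincar\'e series as $H^*(B\SO(d))$. Moreover $H^*(B\SO(n))$ is finite over the subring generated by the $q_i(\gamma)$. By \eqref{eqn:qtau}, $H^*(E)$ is finite over the image of $\tau^*$, so this image has the same Krull dimension as $H^*(B\SO(d))$. The latter ring is a domain. Hence $\tau^*$ is injective, and then it is bijective.
\end{proof}

\section{Even dimensions (Proof of Theorem \ref{thm:bundle} for even $d$)}\label{sec:even}

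Let $d=2r$. We use Sullivan's splittings of spaces \cite[Ch.~5]{MM},
\[(\G/\OO)^\wedge_p\simeq B\SO^\wedge_p\times\cokJ_p,\qquad \SG^\wedge_p\simeq J_p\times\cokJ_p,\]
and treat the two factors of $(\G/\OO)^\wedge_p$ separately. Write $M\SO(d)$ for the Thom space of the universal bundle over $B\SO(d)$.

The first factor is handled by the commuting pair.

\begin{lem}\label{lem:KO}
If $d\equiv2\pmod8$, then every map $M\SO(d)\to B\SO^\wedge_2$ is null-homotopic on the bottom cell.
\end{lem}

\begin{proof}
The flat bundle of the pair \eqref{eqn:pair} is pulled back from the nontrivial bundle over $S^2$, whose Thom space is $C=S^d\cup_\eta e^{d+2}$. So the bottom cell extends to a map $f:C\to M\SO(d)$. Since $2\eta=0$, there is a map $g:S^{d+2}\to C$ of degree $2$ on the top cell. The composite $fg$ is null-homotopic, because $\pi_{d+2}M\SO(d)$ is the oriented bordism group of surfaces.

The equivalence $KO\wedge(S^0\cup_\eta e^2)\simeq KU$ gives $[C,B\SO^\wedge_2]\cong\Z^\wedge_2$. The homomorphism
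\[g^*:[C,B\SO^\wedge_2]\to\pi_{d+2}(B\SO^\wedge_2)\cong\Z^\wedge_2\]
is nonzero, since it is multiplication by $2$ on classes that come from the top cell. Hence it is injective. So every map on $M\SO(d)$ becomes null-homotopic on $C$.
\end{proof}

The second factor is handled by a maximal torus. The next lemma is a case of the Segal conjecture for compact Lie groups \cite{Fe}. We deduce it from the case of finite groups.

\begin{lem}\label{lem:segal}
Every map $(\CP^\infty)^{\wedge r}\to\SG^\wedge_p$ is null-homotopic.
\end{lem}

\begin{proof}
As a space, $\SG$ is the basepoint component of $\Omega^\infty S^\infty$, so we must show that a reduced $p$-complete stable cohomotopy group vanishes. The smash product is a stable retract of $BT$, where $T=(S^1)^r$. Let $A_k\subset T$ be the $p^k$-torsion subgroup. The map $\operatorname{colim}BA_k\to BT$ is a mod $p$ equivalence, and the cohomotopy groups involved are profinite. So the group for $BT$ is the inverse limit of the groups for $BA_k$. By Carlsson's theorem \cite{Ca}, the group for $BA_k$ is $I(A_k)\otimes\Z^\wedge_p$, where $I$ is the augmentation ideal of the Burnside ring.

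Consider an orbit $Q=A_{k+j}/H$ and restrict the action to $A_k=p^jA_{k+j}$. If $p^jQ=0$, the restricted action is trivial. Otherwise the restriction consists of $|Q/p^jQ|$ isomorphic orbits, and this number is divisible by $p^j$. Thus restriction carries $I(A_{k+j})$ into $p^jI(A_k)$, and the inverse limit is zero.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:bundle} for even $d$}
By Proposition \ref{prop:total}, the map $\Th(\tau)\to M\SO(d)$ is a mod $p$ equivalence. Lemma \ref{lem:tangent} therefore shows that the $p$-primary part of $[\Sigma]$ extends to a map $M\SO(d)\to(\Top/\OO)^\wedge_p$. Compose it with the map to $B\SO^\wedge_p\times\cokJ_p$. We claim that both components vanish on the bottom cell.

The first component is a torsion element of $\pi_d(B\SO^\wedge_p)$. As $d$ is even, it can only be nonzero when $p=2$ and $d\equiv2\pmod 8$, and then Lemma \ref{lem:KO} applies. For the second, note that the Thom space of the universal bundle restricted to the maximal torus of $\SO(d)$ is $(\CP^\infty)^{\wedge r}$. It contains the bottom cell, and $\cokJ_p$ is a retract of $\SG^\wedge_p$, so Lemma \ref{lem:segal} applies.

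Thus the $p$-primary part of $[\Sigma]$ maps to zero in $\pi_d(\G/\OO)$, and it lies in $\bP_n$. \qed

\section{Odd dimensions (Proof of Theorem \ref{thm:bundle} for odd $d$)}\label{sec:odd}

Let $n=2m$, so that $m\ge4$, and let $\pi$ be as in Theorem \ref{thm:bundle}. Let $T\subset\SO(n)$ be the standard maximal torus, with $H^*(BT;\Z)=\Z[t_1,\dots,t_m]$. Write $E_T\to BT$ for the restriction of $\pi$, and $V$ for the restriction of $\gamma$. We first show that $E_T$ agrees at $p$ with the sphere bundle $S(V)$, and then apply Lemma \ref{lem:product}.

\subsection*{The Euler class}
Let $e\in H^n(BT;\Z)$ be the Euler class of $E_T$. We claim that
\begin{equation}\label{eqn:euler}
e=\lambda\,t_1\cdots t_m\quad\text{with $\lambda$ prime to $p$.}
\end{equation}
This holds modulo $p$, because $e^{p-1}\equiv q_N(\pi)=q_N(\gamma)=(t_1\cdots t_m)^{p-1}$.

Let $T'$ be a maximal torus of $\SO(d)$, which has rank $m-1$. Proposition \ref{prop:total} gives a map
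\[BT'\to B\SO(d)^\wedge_p\simeq E^\wedge_p\to B\SO(n)^\wedge_p.\]
Every map from the classifying space of a torus to $B\SO(n)^\wedge_p$ lifts to $BT^\wedge_p$ \cite[\S8]{DW}. Let $j$ be a lift. The ring $H^*(BT')$ is finite over $H^*(B\SO(d))\cong H^*(E)$, which is a quotient of $H^*(B\SO(n))$. So $j^*$ is surjective in degree $2$, and the kernel of $j^*$ on $\Z^\wedge_p[t_1,\dots,t_m]$ is generated by a linear form $\ell$ that is nonzero modulo $p$. The Euler class of $\pi$ vanishes on $E$, so $\ell$ divides $e$. In particular $\ell$ is congruent modulo $p$ to a unit multiple of some $t_i$.

Let $w$ be an element of the Weyl group that changes the signs of two coordinates other than $t_i$. As $e$ is Weyl invariant, $w\ell$ also divides $e$. If $w\ell\neq\ell$, then the two forms are not proportional, so their product divides $e$. Then $t_i^2$ divides $e$ modulo $p$, which is false. Hence $w\ell=\ell$ for all such $w$, and $\ell$ is a multiple of $t_i$. Permuting coordinates shows that all of $t_1,\dots,t_m$ divide $e$. This proves \eqref{eqn:euler}.

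\subsection*{The spherical fibration}
By \eqref{eqn:euler} and the Gysin sequence,
\[H^*(E_T;\Z^\wedge_p)\cong\Z^\wedge_p[t_1,\dots,t_m]/(t_1\cdots t_m)\cong H^*\big(S(V);\Z^\wedge_p\big).\]
The total space $S(V)$ is the fat wedge of $m$ copies of $\CP^\infty$, that is, the Davis--Januszkiewicz space of the boundary of a simplex. Notbohm--Ray \cite{NR} prove that the $p$-completion of such a space is determined by its $p$-adic cohomology ring. Thus $(E_T)^\wedge_p\simeq S(V)^\wedge_p$.

Every graded automorphism of this ring permutes the $t_i$ up to units, and so it is induced by a self-equivalence of $S(V)^\wedge_p$. We may therefore choose the equivalence to preserve each $t_i$. Then it lies over $BT^\wedge_p=K\big((\Z^\wedge_p)^m,2\big)$ up to homotopy, so the two spherical fibrations have equivalent fiberwise $p$-completions. Stable $p$-complete spherical fibrations over a simply connected base are classified by $B\SG^\wedge_p$ \cite{Su}. We conclude that
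\begin{equation}\label{eqn:J}
\xi-V\in[BT,B\Top]\quad\text{maps to zero in }[BT,B\SG^\wedge_p].
\end{equation}

\subsection*{Computing the obstruction}
Restrict to $M=(\CP^1)^m\subset BT$, where the Euler number is $\lambda$, and put
\[z=y^*(\xi-V)\in\pi_n(B\Top).\]
Since $V$ is a vector bundle, Lemma \ref{lem:product} gives $\partial z=\pm\lambda[\Sigma]$. By \eqref{eqn:J}, the image of $z$ in $\pi_n(B\G)$ has order $u$ prime to $p$. So $uz$ is the image of some $b\in\pi_n(\G/\Top)$. By \eqref{eqn:bP}, $u\lambda[\Sigma]\in\bP_n$. This proves (i).

Now assume the hypotheses of (ii). The reflection $\diag(-1,1,\dots,1)\in\OO(n)$ normalizes $T$, and it acts on $M$ by a reflection $\sigma$ of the first factor. Both $\xi$ and $V$ are pulled back from $B\OO(n)$, so $\sigma^*(\xi-V)=\xi-V$. Since $\sigma y=-y$, we get $2z=0$.

As $4$ divides $n$, the group $\pi_n(\G/\Top)$ is infinite cyclic. It injects into $\pi_n(B\Top)$, because $\pi_{n+1}(B\G)$ is finite. Hence $2z=0$ forces $b=0$, and so $uz=0$. Since $u$ is odd, $z=0$. Therefore $\lambda[\Sigma]=0$ with $\lambda$ odd, which proves (ii). \qed

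\section{Diffeomorphism groups (Proofs of Theorems \ref{thm:full} and \ref{thm:oriented})}\label{sec:groups}

A homotopy equivalence between classifying spaces produces a $\Sigma$-bundle over $B\SO(n)$. To apply Theorem \ref{thm:bundle}, we must show that this bundle has $q\neq1$. In the following proposition, $q'$ need not be related to the universal $\Sigma$-bundle.

\begin{prop}\label{prop:nontrivial}
Let $\phi:B\SO(n)\to B\Diff^+(\Sigma)$ classify $\pi:E\to B\SO(n)$. If there is a Wu system $q'$ on $B\Diff^+(\Sigma)$ with $\phi^*q'=q(\gamma)$, then $q(\pi)\ne1$.
\end{prop}

\begin{proof}
Suppose that $q(\pi)=1$. Let $i:BA\to B\SO(n)$ be the inclusion of the subgroup from Section \ref{sec:wu}. We lift $\phi i$ to an $H$-space, and then use the multiplication to reach a contradiction.

\subsubsection*{Step 1 (lifting to $E$)}
The mod $p$ Euler class of $\pi$ vanishes. For $p=2$ it equals $q_n(\pi)$. For odd $p$, either it lies in a zero group or its $(p-1)$st power is $q_N(\pi)$. So there is an exact sequence
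\[0\to H^*(B\SO(n))\xrightarrow{\ \pi^*\ }H^*(E)\xrightarrow{\ \delta\ }\widetilde H^{*+1}(\Th(\pi))\to0.\]
Let $v\in H^*(E)$ be homogeneous, and write $\delta v=bU$, so that $|b|=|v|-d$. If $p$ and $|v|$ are both odd, then $v^p=0$. Otherwise $v^p=P^av$, where $P^a$ is the top operation in degree $|v|$. Since $P(U)=U$, we get $\delta(v^p)=(P^ab)U$, which vanishes by instability. Thus $\pi^*$ is injective and its image contains all $p$th powers, so it is an $F$-isomorphism.

An $F$-isomorphism induces a bijection on sets of unstable algebra maps to $H^*(BA)$ \cite{HLS}. For a simply connected space $Z$ of finite type, Lannes' theorem \cite{La} identifies $[BA,Z]$ with the set of unstable algebra maps $H^*(Z)\to H^*(BA)$. Therefore $[BA,E]\to[BA,B\SO(n)]$ is a bijection. Let $s:BA\to E$ correspond to $i$. For $w\in W$ we have $iw\simeq i$, and hence $sw\simeq s$.

\subsubsection*{Step 2 (lifting to the frame bundle)}
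Every oriented vector bundle over $BA$ comes from a representation \cite{DZ}. By Lemma \ref{lem:tangent}, $q(s^*\tau)=1$, so the representation underlying $s^*\tau$ is trivial. Hence $s$ lifts to a map $\tilde s$ into the oriented frame bundle of $\tau$. Every map $BA\to\SO(d)$ is null-homotopic by Miller's theorem \cite{Mi}, so any two lifts of $s$ are homotopic. It follows that $\tilde sw\simeq\tilde s$ for all $w\in W$.

Let $Y$ be the total space of the oriented vertical frame bundle of the universal $\Sigma$-bundle. The group $\Diff^+(\Sigma)$ acts transitively on oriented frames. The stabilizer of a frame is homotopy equivalent to $\Diff_\partial(\Sigma\setminus\operatorname{int}D^d)$, and $\Sigma\setminus\operatorname{int}D^d$ is a disk by the $h$-cobordism theorem. So $Y\simeq B\Diff_\partial(D^d)$, which is a connected $H$-space under boundary connected sum. From $\tilde s$ we obtain a lift $f:BA\to Y$ of $\phi i$, up to homotopy, with $fw\simeq f$ for all $w\in W$.

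\subsubsection*{Step 3 (multiplying two copies)}
Consider the composite
\[g:B(A\times A)\xrightarrow{\ f\times f\ }Y\times Y\to Y\to B\Diff^+(\Sigma).\]
Its homotopy class is invariant under $W\times W$, and it restricts to $\phi i$ on each factor. By Lemma \ref{lem:split}, in $R(A\times A)$ we have
\[g^*q'=\prod_{k=1}^j\big(1+(\ell_k+\ell'_k)^{p-1}\big),\qquad j\le N,\]
where $\ell_k$ and $\ell'_k$ are linear forms on the first and second factor. The restriction to either factor is $\prod_{k=1}^N(1+x_k^{\,p-1})$. So $j=N$, the lines $\langle\ell_k\rangle$ are the $N$ distinct coordinate lines, and so are the lines $\langle\ell_k'\rangle$.

Choose $w\in W$ that moves $\langle\ell_1\rangle$. By invariance under $(w,1)$, the form $w\ell_1+\ell_1'$ is proportional to some $\ell_k+\ell_k'$. The first components show that $k\neq1$, and the second components show that $k=1$. This is a contradiction.
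\end{proof}

\subsection*{Proof of Theorem \ref{thm:oriented}}
Suppose that $\Phi:B\Diff^+(S^d)\to B\Diff^+(\Sigma)$ is an isomorphism on mod $p$ cohomology. Let $\phi$ be its composite with the map from $B\SO(n)$ given by the linear action. Apply $(\Phi^*)^{-1}$ to the Wu system of the universal $S^d$-bundle. The result is a Wu system $q'$ on $B\Diff^+(\Sigma)$ with $\phi^*q'=q(\gamma)$. By Proposition \ref{prop:nontrivial} and Theorem \ref{thm:bundle}(i), the order of $\Sigma$ in $\Theta_d/\bP_{d+1}$ is prime to $p$. The last assertion of the theorem follows because $\bP_{d+1}=0$ for even $d$. \qed

\subsection*{Proof of Theorem \ref{thm:full}}
Let $\Phi:B\Diff(S^d)\to B\Diff(\Sigma)$ be a homotopy equivalence. The group $\pi_0\Diff(S^d)$ has order $2|\Theta_{d+1}|$, while $\pi_0\Diff^+(\Sigma)$ has order at most $|\Theta_{d+1}|$ by \eqref{eqn:pi0}. So $\Sigma$ has an orientation-reversing diffeomorphism, and $2[\Sigma]=0$.

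Take $p=2$. The linear action and $\Phi$ define a smooth $\Sigma$-bundle over $B\OO(n)$. Its restriction to $B\SO(n)$ is orientable, and is classified by a map $\phi$ to $B\Diff^+(\Sigma)$. Transport the Stiefel--Whitney classes of the universal $S^d$-bundle along $\Phi$ and pull them back to $B\Diff^+(\Sigma)$. This gives a Wu system $q'$ with $\phi^*q'=q(\gamma)$. By Proposition \ref{prop:nontrivial}, Theorem \ref{thm:bundle} applies.

Since $2[\Sigma]=0$, part (i) gives $\Sigma\in\bP_{d+1}$. So $\Sigma$ is standard if $d$ is even, and it is the standard sphere or the Kervaire sphere if $d\equiv1\pmod4$. If $d\equiv3\pmod4$, then $\Sigma$ has odd order by part (ii), and it is again standard. \qed

\end{document}
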